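\documentclass[a4paper,oneside,11pt]{article}

\usepackage{geometry}
\usepackage{amsmath,amsfonts,amssymb,amsthm}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage[english]{babel}

\newcommand{\Out}{\mathrm{Out}}
\newcommand{\Aut}{\mathrm{Aut}}
\newcommand{\vol}{\mathrm{vol}}

\newtheorem{de}{Definition}[section]
\newtheorem{theo}[de]{Theorem}
\newtheorem{prop}[de]{Proposition}
\newtheorem{lemma}[de]{Lemma}
\newtheorem{cor}[de]{Corollary}
\theoremstyle{remark}
\newtheorem{rk}[de]{Remark}
\newtheorem{question}[de]{Question}

\title{Hyperbolic actions of finite index subgroups of $\Out(F_N)$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $N\ge 4$. We prove that no power of a Nielsen automorphism is loxodromic in any action of any finite index subgroup of $\Out(F_N)$ on a Gromov hyperbolic space. This gives a negative answer to a question of Bestvina. We then show that on the stabilizer of a decomposition of $F_N$ into two nonabelian free factors, all such actions are dominated by outer space: displacement in the hyperbolic space is at most quadratic in displacement for the Lipschitz metric. It is at most linear if the space is a quasi-tree, or if the whole group acts. Together with a theorem of Bestvina and Feighn, this shows that an element of the stabilizer can be made loxodromic if and only if it grows exponentially. We deduce that no finite index subgroup of $\Out(F_N)$ acts properly on a finite product of quasi-trees, and we derive consequences for random walks.
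\end{abstract}

\section*{Introduction}

Actions on Gromov hyperbolic spaces have become a basic tool in the study of $\Out(F_N)$, the best known being those on the free factor complex \cite{BF14a} and on the free splitting complex \cite{HM13}. The theory of random walks is a good example. Extending work of Kaimanovich and Masur on mapping class groups \cite{KM96}, Horbez identified the Poisson boundary of a nonelementary random walk on $\Out(F_N)$ with the Gromov boundary of the free factor complex, under entropy and moment conditions \cite{Hor16}. This has since been generalized to large classes of hyperbolic actions \cite{MT18,CFFT25}. Such theorems only concern the part of the group that the chosen space detects, and the free factor complex only detects fully irreducible automorphisms. Our goal is to understand how much of $\Out(F_N)$ can be detected if one is free to choose the hyperbolic space, and to pass to a finite index subgroup.

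We say that an element $\Phi$ of a group is \emph{virtually loxodromic} if there is a finite index subgroup $\Gamma$, acting by isometries on a geodesic hyperbolic space, in which some power of $\Phi$ is loxodromic. No properness, coboundedness or acylindricity is required. Bestvina, Bromberg and Fujiwara have shown that all infinite order elements of mapping class groups are virtually loxodromic \cite{BBF15}; passing to a finite index subgroup is what makes this possible for Dehn twists. Bestvina and Feighn have shown that all exponentially growing elements of $\Out(F_N)$ are virtually loxodromic \cite{BF14b}. In his ICM survey \cite{Bes22}, Bestvina asked whether this holds for all infinite order elements of $\Out(F_N)$, and singled this out as the key question for understanding the group by hyperbolic methods. The answer is no. Recall that a \emph{Nielsen automorphism} replaces an element $x$ of a basis by $xy$, where $y$ is another element of the basis, and fixes the rest of the basis.

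\begin{theo}\label{intro-nielsen}
For all $N\ge 4$, Nielsen automorphisms are not virtually loxodromic in $\Out(F_N)$.
\end{theo}

The bound on $N$ is optimal (Remark \ref{rank-three}). Theorem \ref{intro-nielsen} is a special case of a classification. A decomposition $F_N=A\ast B$ gives an embedding of $\Aut(A)\times\Aut(B)$ into $\Out(F_N)$.

\begin{theo}\label{intro-classification}
Let $F_N=A\ast B$, where $A$ and $B$ have rank at least $2$. An element of $\Aut(A)\times\Aut(B)$ is virtually loxodromic in $\Out(F_N)$ if and only if it grows exponentially.
\end{theo}

This settles Bestvina's question for every automorphism of a free group, once two fixed generators have been added to the group. The new implication follows from our main result, which compares an arbitrary hyperbolic action with the action on Culler and Vogtmann's outer space $CV_N$, equipped with the Lipschitz metric $d$.

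\begin{theo}\label{intro-domination}
Let $F_N=A\ast B$, where $A$ and $B$ have rank at least $2$. Let $\Gamma$ be a finite index subgroup of $\Out(F_N)$ acting by isometries on a geodesic hyperbolic space $X$, let $o\in X$ and let $T_0\in CV_N$. There exists $K>0$ such that for all $\Phi\in\Gamma\cap(\Aut(A)\times\Aut(B))$, we have
\begin{displaymath}
d_X(o,\Phi o)\le K(1+d(T_0,\Phi T_0))^2.
\end{displaymath}
If $X$ is a quasi-tree, or if $\Gamma=\Out(F_N)$, the exponent $2$ can be replaced by $1$.
\end{theo}

In the last two cases, the translation length of $\Phi$ in $X$ is therefore bounded by a constant times the logarithm of its growth rate. Handel and Mosher have obtained such a bound for the free splitting complex, valid on all of $\Out(F_N)$ \cite{HM22}. The point of Theorem \ref{intro-domination} is that nothing is assumed about the action. Its analogue for mapping class groups and Teichm\"uller spaces is false, as Dehn twists show. It can instead be viewed as a weak form of Haettel's theorem that higher rank lattices have no loxodromic elements in their hyperbolic actions \cite{Hae20}.

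Mapping class groups act on finite products of quasi-trees with undistorted orbits \cite{BBF21}. For $\Out(F_N)$, we get the following.

\begin{cor}\label{intro-products}
Let $N\ge 4$. No finite index subgroup of $\Out(F_N)$ acts on a finite product of hyperbolic spaces with quasi-isometrically embedded orbits, and none acts metrically properly on a finite product of quasi-trees.
\end{cor}

For random walks on $\Aut(A)\times\Aut(B)$, we obtain that the drift in outer space controls the drift in every hyperbolic $\Out(F_N)$-space. We also find nonamenable subgroups of $\Out(F_N)$ whose Poisson boundaries are not detected by any hyperbolic action of a finite index subgroup (Corollary \ref{random-walks}). Thus, in contrast with the nonelementary case \cite{Hor16}, these boundaries cannot be described using a hyperbolic space for the ambient group.

We now outline the proofs. If $\Phi$ is virtually loxodromic, then a finite index subgroup of its centralizer carries a homogeneous quasimorphism which does not vanish on $\Phi$. Let $F_N=D\ast C$, and let $\Phi$ conjugate $D$ by one of its elements and fix $C$. We attach a transvection to every half-edge of the Cayley tree of $C$. The transvections around a vertex commute and their product is $\Phi$, and the same holds for the two halves of an edge. Summing the values of the quasimorphism over a finite quotient of the tree, we find that its value on $\Phi$ is killed by an Euler characteristic, which is nonzero if $C$ is nonabelian. A second computation in a finite graph reduces the case of transvections to this one. To pass to Theorem \ref{intro-domination}, we show that every automorphism is a product of logarithmically many transvections along long words, and that each of these moves the basepoint of $X$ by a logarithmic amount.

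Linear relations between commuting transvections were used by Gersten \cite{Ger94} and Bridson \cite{Bri11} to obstruct actions on $\mathrm{CAT}(0)$ spaces, and we owe to their work the idea of testing translation lengths on such relations and on centralizers. Our second computation is a variation, for quasimorphisms, on Farb and Hensel's use of edge slides in the homology of finite covers of graphs \cite{FH17}. The factorization into transvections is obtained by accelerating Stallings folds \cite{Sta83}, in the spirit of Agol, Hass and Thurston's algorithm \cite{AHT06} and of Dynnikov's compressed word length on mapping class groups \cite{Dyn22}.

\section{Preliminaries on $\Out(F_N)$ and hyperbolic spaces}

\subsection{The Lipschitz metric and growth}\label{sec-growth}

We fix a basis $\mathcal{B}$ of $F_N$. We write $|g|$ for the word length of $g\in F_N$, and $|g|_c$ for its cyclically reduced length. For $\Phi\in\Out(F_N)$, let
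\begin{displaymath}
\|\Phi\|:=\sup_{g\neq 1}\frac{|\Phi(g)|_c}{|g|_c}.
\end{displaymath}
By White's formula for the Lipschitz metric (see \cite{FM11}), the supremum can be taken over a fixed finite set of elements, and for all $T_0\in CV_N$, the difference $d(T_0,\Phi^{-1}T_0)-\log\|\Phi\|$ is bounded independently of $\Phi$. The \emph{growth rate} of $\Phi$ is $\lambda(\Phi):=\lim_n\|\Phi^n\|^{1/n}$. Either $\lambda(\Phi)>1$, and $\Phi$ \emph{grows exponentially}, or else $\|\Phi^n\|$ is bounded by a polynomial in $n$, and $\Phi$ \emph{grows polynomially} \cite{BH92}.

\begin{theo}\label{BF}(Bestvina--Feighn \cite{BF14b})
The group $\Out(F_N)$ acts on a finite product of hyperbolic spaces, permuting the factors, so that every exponentially growing element has positive translation length. In particular, such elements are virtually loxodromic.
\end{theo}

\subsection{Transvections and partial conjugations}

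Automorphisms are composed as maps, and we use the same notation for their outer classes. Let $x\in\mathcal{B}$, and let $w$ be a word in the other basis elements. The \emph{transvections} $R_x(w)$ and $L_x(w)$ fix $\mathcal{B}\smallsetminus\{x\}$, and send $x$ to $xw$ and to $w^{-1}x$, respectively. The maps $R_x$ and $L_x$ are homomorphisms with commuting images, and inverting $x$ conjugates one to the other. If an automorphism $\alpha$ fixes $x$ and preserves $\langle\mathcal{B}\smallsetminus\{x\}\rangle$, then
\begin{equation}\label{equivariance}
\alpha R_x(w)\alpha^{-1}=R_x(\alpha(w))\quad\text{and}\quad\alpha L_x(w)\alpha^{-1}=L_x(\alpha(w)).
\end{equation}

Let $\mathcal{B}=\mathcal{D}\sqcup\mathcal{C}$, and let $F_N=D\ast C$ be the corresponding decomposition. For $w\in D$, the \emph{partial conjugation} $I_D(w)$ sends every $g\in D$ to $wgw^{-1}$, and fixes $C$ pointwise. The homomorphisms $I_D$ and $I_C$ have commuting images.

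\begin{lemma}\label{relations}
Let $w\in D$. The elements $R_x(w)$ and $L_x(w)$, for $x\in\mathcal{C}$, commute pairwise, and the following relations hold in $\Out(F_N)$:
\begin{align}
I_D(w)&=\prod_{x\in\mathcal{C}}R_x(w)L_x(w),\label{vertex}\\
I_D(w)&=\left(I_C(x)R_x(w)I_C(x)^{-1}\right)L_x(w)\quad\text{for all }x\in\mathcal{C}.\label{edge}
\end{align}
The two factors on the right-hand side of \eqref{edge} commute.
\end{lemma}

\begin{proof}
The transvections commute because they all fix $w$. Their product fixes $D$ and sends every $x\in\mathcal{C}$ to $w^{-1}xw$. Composing it with conjugation by $w$ gives \eqref{vertex}. The automorphism $I_C(x)R_x(w)I_C(x)^{-1}$ fixes $D$, sends $x$ to $xw$, and sends every other $y\in\mathcal{C}$ to $w^{-1}yw$. It is therefore the product of all the above transvections except $L_x(w)$.
\end{proof}

\subsection{Quasimorphisms}

A map $f:Z\to\mathbb{R}$ on a group is a \emph{quasimorphism} if its \emph{defect} $\sup_{g,h}|f(gh)-f(g)-f(h)|$ is finite. It is \emph{homogeneous} if $f(g^n)=nf(g)$ for all $g\in Z$ and $n\in\mathbb{Z}$. Every quasimorphism is at bounded distance from a unique homogeneous one. Homogeneous quasimorphisms are invariant under conjugation, and additive on commuting elements.

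When $f$ is a homogeneous quasimorphism on a finite index subgroup $Z_0$ of $Z$, we always extend it to $Z$ by setting $f(z):=f(z^m)/m$ for any $m\ge 1$ with $z^m\in Z_0$. This extension need not be a quasimorphism. However, it is additive on commuting elements, it is invariant under conjugation by $Z_0$, and it does not change if $Z_0$ is replaced by a smaller finite index subgroup.

\subsection{Isometries of hyperbolic spaces}

Let $X$ be a geodesic space with basepoint $o$, whose Gromov products at $o$ satisfy $(x|z)\ge\min\{(x|y),(y|z)\}-\delta$; we choose $\delta$ so that this holds at every basepoint. For an isometry $g$, we set $|g|_X:=d_X(o,go)$. Its \emph{translation length} is $\tau_X(g):=\lim_n|g^n|_X/n$, and $g$ is \emph{loxodromic} if $\tau_X(g)>0$.

Suppose that a group $Z$ acts on $X$ and fixes a point $\xi\in\partial X$, and let $(x_n)$ converge to $\xi$. Then $g\mapsto\limsup_n(d_X(o,x_n)-d_X(go,x_n))$ is a quasimorphism on $Z$. The associated homogeneous quasimorphism $\beta$ is the \emph{Busemann quasimorphism}, and $\beta(g)\neq 0$ if and only if $g$ is loxodromic \cite[Section 4.1]{Man08}. The upper and lower limits of $(go|x_n)$ differ by at most $\delta$, so there is a constant $c$ such that
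\begin{equation}\label{busemann}
2\liminf_n\,(go|x_n)\ge |g|_X-|\beta(g)|-c\quad\text{for all }g\in Z.
\end{equation}
We apply this to $g^{-1}$ and $h$, and use hyperbolicity to bound $2(g^{-1}o|ho)=|g|_X+|h|_X-|gh|_X$ from below. We get that for all $g,h\in Z$,
\begin{equation}\label{focal}
|gh|_X\le\max\{|g|_X,|h|_X\}+\max\{|\beta(g)|,|\beta(h)|\}+c+2\delta.
\end{equation}

The next lemma is essentially classical, see \cite[Chapter 9]{CDP90}. We include a proof, since we need its quantitative form.

\begin{lemma}\label{no-loxodromic}
Let $Q$ be a group acting on $X$ without loxodromic elements.
\begin{enumerate}
\item If $Q$ is finitely generated, there exists $K$ such that $|g|_X\le K\log(2+n)$ for all $g\in Q$ of word length at most $n$. If in addition $X$ is a quasi-tree, then $Q$ has bounded orbits.
\item If $Q$ has unbounded orbits, then they have exactly one limit point $\xi_Q\in\partial X$. This point is fixed by every isometry that normalizes the image of $Q$, and it is the only point of $\partial X$ fixed by $Q$.
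\end{enumerate}
\end{lemma}

\begin{proof}
We use Delzant's criterion \cite{Del96}: if $a>0$ and
\begin{displaymath}
d_X(x_{n-1},x_{n+1})\ge\max\{d_X(x_{n-1},x_n),d_X(x_n,x_{n+1})\}+2\delta+a
\end{displaymath}
for all $n$, then $d_X(x_n,x_p)\ge a|n-p|$ for all $n,p$. Applied to the orbit of $g\in Q$, it gives $|g^2|_X\le|g|_X+2\delta$, that is $(g^{-1}o|go)\ge|g|_X/2-\delta$. We claim that
\begin{equation}\label{ultrametric}
|gh|_X\le\max\{|g|_X,|h|_X\}+6\delta\quad\text{for all }g,h\in Q.
\end{equation}
Otherwise $(g^{-1}o|ho)<\min\{|g|_X,|h|_X\}/2-3\delta$. In the inequality
\begin{displaymath}
(g^{-1}o|ho)\ge\min\{(g^{-1}o|go),(go|h^{-1}o),(h^{-1}o|ho)\}-2\delta,
\end{displaymath}
the minimum is then attained by the middle term, so $|hg|_X\ge|gh|_X-4\delta$. Thus both $|gh|_X$ and $|hg|_X$ exceed $\max\{|g|_X,|h|_X\}+2\delta$. Delzant's criterion applied to $o,go,gho,ghgo,\dots$ shows that $gh$ is loxodromic, a contradiction.

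Repeatedly cutting a word in half and using \eqref{ultrametric} gives the logarithmic bound. If $X$ is a quasi-tree, then any path between two points passes uniformly close to a midpoint of these points \cite{Man05}. Applying this to the path traced by a word for $g$, we find $h\in Q$ such that $|h|_X$ and $|h^{-1}g|_X$ are at most $|g|_X/2+K'$, with $K'$ independent of $g$. By \eqref{ultrametric}, we have $|g|_X\le 2K'+12\delta$.

Finally, \eqref{ultrametric} gives $(go|ho)\ge\min\{|g|_X,|h|_X\}/2-3\delta$. So all sequences in $Qo$ that leave every bounded set converge to the same point $\xi_Q$, which is therefore fixed by the normalizer. If $Q$ fixes $\xi\in\partial X$, then its Busemann quasimorphism vanishes, and \eqref{busemann} shows that $\xi=\xi_Q$.
\end{proof}

\section{Transvections in hyperbolic actions}\label{sec-transvections}

The goal of this section is the following statement, which contains Theorem \ref{intro-nielsen}.

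\begin{theo}\label{invisible}
Let $\Phi\in\Out(F_N)$ be conjugate to one of the following elements:
\begin{enumerate}
\item a partial conjugation $I_D(w)$, where $D$ is generated by at most $N-2$ elements of $\mathcal{B}$ and $w\in D$, or
\item a transvection $R_x(w)$ or $L_x(w)$, where $w$ involves at most $N-3$ elements of $\mathcal{B}\smallsetminus\{x\}$.
\end{enumerate}
Then $\Phi$ is not virtually loxodromic, and every homogeneous quasimorphism on a finite index subgroup of $\Out(F_N)$ vanishes on $\Phi$.
\end{theo}

\begin{rk}\label{rank-three}
In $\Out(F_3)$, Nielsen automorphisms are virtually loxodromic. This follows from a construction of Lubotzky recorded in \cite{BV06}. Let $F_3=\langle a,b,c\rangle$, and consider the index $2$ subgroup containing $a$ and $b$. Its stabilizer in $\Aut(F_3)$ acts on the $(-1)$-eigenspace of the deck transformation in its homology, which has rank $2$. Inner automorphisms act by $\pm 1$, and $a\mapsto ab$ acts by an elementary matrix. We get a homomorphism from a finite index subgroup of $\Out(F_3)$ to $\mathrm{PGL}_2(\mathbb{Z})$, a group which acts properly on a tree. This also shows that factors of rank $1$ cannot be allowed in Theorems \ref{intro-classification} and \ref{intro-domination}.
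\end{rk}

\subsection{Reduction to quasimorphisms on centralizers}

Theorem \ref{invisible} will follow from the next two propositions. In both, $Z$ is a subgroup of $\Out(F_N)$, and $f$ is a homogeneous quasimorphism on a finite index subgroup $Z_0$ of $Z$.

\begin{prop}\label{euler}
Let $\mathcal{B}=\mathcal{D}\sqcup\mathcal{C}$, where $\mathcal{C}$ has at least two elements, and let $w\in D$. If $Z$ contains $I_C(C)$, and contains $R_x(w)$ and $L_x(w)$ for all $x\in\mathcal{C}$, then $f(I_D(w))=0$.
\end{prop}

\begin{prop}\label{slides}
Let $x,y,z\in\mathcal{B}$ be distinct, and let $w$ be a word in the other basis elements. If $Z$ contains $L_x(\langle w,y,z\rangle)$, $R_y(w)$, $L_y(w)$ and $R_z(w)$, then $f(L_x(w))=0$.
\end{prop}

\begin{proof}[Proof of Theorem \ref{invisible}]
Both conclusions are invariant under conjugation, since they concern all finite index subgroups. The statement about quasimorphisms follows from the two propositions with $Z=\Out(F_N)$.

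Assume that a power of $\Phi$ is loxodromic for an action of a finite index subgroup $\Gamma$. Let $Z$ be the centralizer of $\Phi$ in $\Out(F_N)$. The group $Z_0:=Z\cap\Gamma$ fixes the attracting point of this power, and the corresponding Busemann quasimorphism $\beta$ satisfies $\beta(\Phi)\neq 0$.

If $\Phi=I_D(w)$, then $Z$ satisfies the hypotheses of Proposition \ref{euler} by Lemma \ref{relations}. Hence $\beta(\Phi)=0$, a contradiction. This settles the first case.

Now let $\Phi=R_x(w)$. Write $\mathcal{B}=\mathcal{D}\sqcup\{x\}\sqcup\mathcal{P}$, with $w\in D$ and $\mathcal{P}$ of cardinality at least $2$, and let $P:=\langle\mathcal{P}\rangle$. The group $Z$ contains the image of $L_x$, the group $I_P(P)$, and the transvections $R_y(w)$ and $L_y(w)$ for $y\in\mathcal{P}$. Proposition \ref{slides} gives $\beta(L_x(w))=0$. Proposition \ref{euler}, applied to the decomposition $F_N=(D\ast\langle x\rangle)\ast P$, shows that $\beta$ vanishes on
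\begin{displaymath}
\Psi:=\prod_{y\in\mathcal{P}}R_y(w)L_y(w).
\end{displaymath}
By \eqref{vertex}, the element $I_D(w)$ is the product of the commuting elements $\Phi$, $L_x(w)$ and $\Psi$. Hence $\beta(I_D(w))=\beta(\Phi)\neq 0$. So a power of $I_D(w)$ is loxodromic, which contradicts the first case.
\end{proof}

\subsection{An Euler characteristic count}

\begin{proof}[Proof of Proposition \ref{euler}]
Let $C_0:=I_C^{-1}(Z_0)$, a subgroup of $C$ of some finite index $n$. For $x\in\mathcal{C}$ and $g\in C$, set
\begin{displaymath}
r_x(g):=f\left(I_C(g)R_x(w)I_C(g)^{-1}\right),\qquad l_x(g):=f\left(I_C(g)L_x(w)I_C(g)^{-1}\right).
\end{displaymath}
These numbers only depend on the coset $C_0g$. Let $t:=f(I_D(w))$. We conjugate \eqref{vertex} and \eqref{edge} by $I_C(g)$, which commutes with $I_D(w)$. As $f$ is additive on commuting elements, we obtain
\begin{displaymath}
t=\sum_{x\in\mathcal{C}}(r_x(g)+l_x(g)),\qquad\text{and}\qquad t=r_x(gx)+l_x(g)\quad\text{for all }x\in\mathcal{C}.
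\end{displaymath}
Let $S$ be the sum of $r_x(g)+l_x(g)$ over all $x\in\mathcal{C}$ and all cosets $C_0g$. The first relation gives $S=nt$. Right multiplication by $x$ permutes the cosets, so the second relation gives $S=n\,\mathrm{card}(\mathcal{C})\,t$. Since $\mathrm{card}(\mathcal{C})\ge 2$, we have $t=0$.
\end{proof}

\subsection{Sliding edges in a finite cover}

\begin{proof}[Proof of Proposition \ref{slides}]
We can assume that $Z_0$ is normal in $Z$. Let $W$ be the preimage of $Z_0$ under $L_x$ in $\langle w,y,z\rangle$. It is a normal subgroup of finite index, on which $q:=f\circ L_x$ is a homogeneous quasimorphism. After replacing $w$ by a power, and keeping the same group $W$, we can assume that $w\in W$ and that $R_y(w)$, $L_y(w)$ and $R_z(w)$ belong to $Z_0$.

Let $P:=\langle y,z\rangle$, and let $\overline{P}$ be the finite group $P/(P\cap W)$. The formula $\varphi(h):=q(hwh^{-1})$ defines a function on $\overline{P}$. We will show that $\varphi=0$, which is enough as $\varphi(1)=f(L_x(w))$.

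Let $v\in P\cap W$, viewed as a loop in the Cayley graph of $\overline{P}$ with respect to $\{y,z\}$. The automorphism $\alpha:=R_y(w)^n$ inserts $w^n$ after each occurrence of $y$ in $v$, and $w^{-n}$ before each occurrence of $y^{-1}$. Thus
\begin{displaymath}
\alpha(v)=(h_1w^{\epsilon_1n}h_1^{-1})\cdots(h_pw^{\epsilon_pn}h_p^{-1})\,v,
\end{displaymath}
where the $h_j$ are the prefixes of $v$ that end at the places of insertion, and $\epsilon_j=\pm 1$. The image of $h_j$ in $\overline{P}$ is the terminal vertex of the $j$-th $y$-edge crossed by the loop, and $\epsilon_j$ records the direction of this crossing. By \eqref{equivariance}, we have $q(\alpha(v))=q(v)$. As $p$ does not depend on $n$, the quantity $n\sum_j\epsilon_j\varphi(h_j)$ is bounded, so $\sum_j\epsilon_j\varphi(h_j)=0$.

This holds for all loops based at the identity. In other words, the $1$-cochain $c_1$ that takes the value $\varphi(hy)$ on the edge from $h$ to $hy$, and vanishes on $z$-edges, is a coboundary. The same argument with $L_y(w)^{-n}$ shows that the cochain $c_2$ with value $\varphi(h)$ on the edge from $h$ to $hy$, and zero on $z$-edges, is a coboundary. Using $R_z(w)^n$, so is the cochain $c_3$ with value $\varphi(hz)$ on the edge from $h$ to $hz$, and zero on $y$-edges.

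Evaluating $c_1$ on $y$-cycles and $c_3$ on $z$-cycles, we see that $\varphi$ sums to zero on every coset $h\langle y\rangle$ and on every coset $h\langle z\rangle$. Write $c_1-c_2$ as the coboundary of a function $\psi$, so that
\begin{displaymath}
\psi(hy)-\psi(h)=\varphi(hy)-\varphi(h)\qquad\text{and}\qquad\psi(hz)=\psi(h).
\end{displaymath}
Then $\varphi-\psi$ is constant on the cosets $h\langle y\rangle$, and $\psi$ is constant on the cosets $h\langle z\rangle$. Therefore
\begin{displaymath}
\sum_{h\in\overline{P}}\varphi(h)^2=\sum_{h\in\overline{P}}\varphi(h)(\varphi(h)-\psi(h))+\sum_{h\in\overline{P}}\varphi(h)\psi(h)=0.\qedhere
\end{displaymath}
\end{proof}

\section{Comparison with outer space}\label{sec-comparison}

\subsection{Statement of the main result, and reduction to a factorization}

In this section, we let $F_N=A\ast B$, where both factors have rank at least $2$, and we set $H:=\Aut(A)\times\Aut(B)$. We take for $\mathcal{B}$ the union of a basis of $A$ and a basis of $B$. Since $|\Phi|_X=|\Phi^{-1}|_X$, the discussion in Section \ref{sec-growth} shows that the following statement implies Theorem \ref{intro-domination}.

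\begin{theo}\label{domination}
Let $\Gamma$ be a finite index subgroup of $\Out(F_N)$.
\begin{enumerate}
\item For every action of $\Gamma$ on a hyperbolic space $X$, there exists $K$ such that $|\Phi|_X\le K(1+\log\|\Phi\|)^2$ for all $\Phi\in\Gamma\cap H$.
\item If $X$ is a quasi-tree, or if $\Gamma=\Out(F_N)$, there exists $K$ such that for all $\Phi\in\Gamma\cap H$, we have $|\Phi|_X\le K(1+\log\|\Phi\|)$, and hence $\tau_X(\Phi)\le K\log\lambda(\Phi)$.
\item For every homogeneous quasimorphism $f$ on $\Gamma$, there exists $K$ such that $|f(\Phi)|\le K\log\lambda(\Phi)$ for all $\Phi\in\Gamma\cap H$.
\end{enumerate}
\end{theo}

\begin{proof}[Proof of Theorem \ref{intro-classification}]
If $\Phi\in H$ grows polynomially, then $|\Phi^n|_X=O((\log n)^2)$ for the powers of $\Phi$ that lie in $\Gamma$, so they are not loxodromic. The converse is Theorem \ref{BF}.
\end{proof}

\begin{question}
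We do not know whether the square is needed in the first assertion of Theorem \ref{domination}. Our methods also leave open the case of polynomially growing elements with no power in a subgroup of the form $H$. Which of these are virtually loxodromic? The first case to consider is $R_x(w)$, where $w$ lies in no proper free factor of $\langle\mathcal{B}\smallsetminus\{x\}\rangle$.
\end{question}

For $\varphi\in\Aut(A)$, let $\|\varphi\|_A$ be the maximal length of the image of a basis element. An automorphism of $A$ is \emph{elementary of size at most $s$} if it is a signed permutation of the basis, or a transvection $R_x(w)$ or $L_x(w)$ of $A$ with $|w|\le s$. Theorem \ref{domination} will be deduced from Theorem \ref{invisible} and from the following proposition, whose proof occupies Sections \ref{sec-graphs} and \ref{sec-scales}.

\begin{prop}\label{factorization}
There exists $K_0$, only depending on the rank of $A$, such that every $\varphi\in\Aut(A)$ can be written as
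\begin{displaymath}
\varphi=I_A(u)\,\theta_1\cdots\theta_n,
\end{displaymath}
where $n\le K_0(1+\log\|\varphi\|_A)$, each $\theta_i$ is elementary of size at most $K_0\|\varphi\|_A$, and $|u|\le K_0\|\varphi\|_A^2$.
\end{prop}

\begin{proof}[Proof of Theorem \ref{domination}]
Let $\Phi=(\varphi,\psi)\in H$. If $a\in A$ and $b\in B$ are basis elements, then $|\Phi(ab)|_c=|\varphi(a)|+|\psi(b)|$. Hence $\|\varphi\|_A$ and $\|\psi\|_B$ are at most $2\|\Phi\|$.

We first extend displacement to the whole group. Choose a set $\mathcal{R}$ of representatives of the cosets in $\Gamma\backslash\Out(F_N)$, containing the identity. For $r\in\mathcal{R}$ and $g\in\Out(F_N)$, write $rg=\gamma(r,g)r'$ with $\gamma(r,g)\in\Gamma$ and $r'\in\mathcal{R}$, and set
\begin{displaymath}
\mathcal{L}(g):=\max_{r\in\mathcal{R}}|\gamma(r,g)|_X.
\end{displaymath}
As $\gamma(r,gh)=\gamma(r,g)\gamma(r',h)$, the function $\mathcal{L}$ is subadditive. Moreover $|g|_X\le\mathcal{L}(g)$ for $g\in\Gamma$. By symmetry between $A$ and $B$, it is enough to bound $\mathcal{L}(\varphi)$ for $\varphi\in\Aut(A)$.

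For a basis element $x$ of $A$, let $A_x$ be generated by the other basis elements of $A$; it has rank at most $N-3$. Let $\rho:E\to\Out(F_N)$ be one of the finitely many homomorphisms $R_x|_{A_x}$, $L_x|_{A_x}$ and $I_A$. Let $E_0\subseteq E$ be the preimage of the normal core of $\Gamma$. For $w\in E_0$, we have $\gamma(r,\rho(w))=r\rho(w)r^{-1}$. By Theorem \ref{invisible}, the groups $r\rho(E_0)r^{-1}$ contain no loxodromic element. As $E_0$ has finite index in $E$, Lemma \ref{no-loxodromic} yields $K_1$ such that
\begin{equation}\label{syllable}
\mathcal{L}(\rho(w))\le K_1\log(2+|w|)\quad\text{for all }w\in E.
\end{equation}
Together with Proposition \ref{factorization}, this proves the first assertion.

If $X$ is a quasi-tree, Lemma \ref{no-loxodromic} shows that $\mathcal{L}$ is bounded on each $\rho(E)$, and Proposition \ref{factorization} gives the linear bound. For the third assertion, we replace $|\gamma|_X$ in the definition of $\mathcal{L}$ by the sum of $|f(\gamma)|$ and the defect of $f$. The resulting function is subadditive, and it is bounded on each $\rho(E)$ by Theorem \ref{invisible}. So $|f(\Phi)|\le K(1+\log\|\Phi\|)$. The bounds involving $\lambda(\Phi)$ follow by passing to powers of $\Phi$.

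There remains the case where $\Gamma=\Out(F_N)$. If all the groups $\rho(E)$ have bounded orbits, we conclude as for quasi-trees. Otherwise, we claim that $\Aut(A)$ fixes a point of $\partial X$. If $I_A(A)$ has unbounded orbits, this follows from Lemma \ref{no-loxodromic}, since it is normal in $\Aut(A)$. Suppose instead that some $R_x(A_x)$ or $L_x(A_x)$ has unbounded orbits, and let $y,z$ be distinct basis elements of $B$. For $\alpha\in\Aut(A)$, the groups $R_y(\alpha(A_x))$ and $R_z(A_x)$ are conjugate to it, so they have unbounded orbits and no loxodromic element. They commute, so they have the same limit point $\xi$ by Lemma \ref{no-loxodromic}, and $\xi$ does not depend on $\alpha$. By \eqref{equivariance}, the group $\Aut(A)$ permutes the groups $R_y(\alpha(A_x))$. Hence it fixes $\xi$, as claimed.

Let $\beta$ be the corresponding Busemann quasimorphism on $\Aut(A)$, and let $\Delta$ be its defect. It vanishes on each of the $n+1$ factors in Proposition \ref{factorization}, because none of them is loxodromic. So $|\beta|\le j\Delta$ on a product of $j$ factors. Let $M_i$ be the maximal displacement of $o$ under a product of at most $2^i$ consecutive factors. By \eqref{syllable}, we have $M_0=O(1+\log\|\varphi\|_A)$, and by \eqref{focal}, we have
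\begin{displaymath}
M_{i+1}\le M_i+2^i\Delta+c+2\delta.
\end{displaymath}
Summing over $i<\lceil\log_2(n+1)\rceil$ gives $|\varphi|_X\le M_0+O(n+1)$, which is the required bound.
\end{proof}

\subsection{Labelled graphs and slides}\label{sec-graphs}

We now prove Proposition \ref{factorization}. Let $k\ge 2$ be the rank of $A$, and let $R$ be the rose whose petals correspond to the basis of $A$. We fix $\varphi\in\Aut(A)$, and set $s:=k\|\varphi\|_A$. Two automorphisms $\psi,\psi'$ of $A$ are \emph{$n$-close} if
\begin{displaymath}
\psi'=I_A(u)\,\psi\,\theta_1\cdots\theta_m,
\end{displaymath}
where $m\le n$, the $\theta_i$ are elementary of size at most $s$, and $|u|\le ns$. This relation is symmetric, and the values of $n$ add up along chains. It is enough to show that $\varphi$ is $n$-close to the identity, with $n$ at most a constant times $1+\log s$.

The \emph{volume} $\vol(Y)$ of a finite graph is its number of edges. A \emph{labelled graph} is a connected graph $G$ of volume at most $s$, with a homotopy equivalence $G\to R$ that sends edges to edges. Every edge path in $G$ is then labelled by a word. Choose a base vertex, a spanning tree, and an ordering and orientation of the $k$ remaining edges. The labels of the associated loops form a basis of $A$, and so define an automorphism, which we call a \emph{reading} of $G$. For instance, $\varphi$ is a reading of the subdivided rose whose petals are labelled by the images under $\varphi$ of the basis elements.

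A \emph{fold} identifies two distinct edges with the same initial vertex and the same label. Their terminal vertices are distinct, because $G\to R$ is $\pi_1$-injective. So a fold is a homotopy equivalence onto a labelled graph with one edge less. A labelled graph that immerses in $R$ is isomorphic to $R$, see \cite{Sta83}.

A \emph{segment} is a nontrivial edge path that crosses no edge twice, and whose interior vertices have valence $2$. Let $\gamma$ be a segment, and let $p$ be a path with the same initial vertex and the same label, which crosses no edge of $\gamma$. The \emph{slide} of $\gamma$ along $p$ consists in folding $\gamma$ onto $p$, edge after edge. A single fold is a special case.

\begin{lemma}\label{cost}
There exists $n_0$, only depending on $k$, such that any two readings of a labelled graph are $n_0$-close, and such that if $G'$ is obtained from $G$ by a slide, then every reading of $G$ is $n_0$-close to every reading of $G'$.
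\end{lemma}

\begin{proof}
Moving the base vertex along the spanning tree conjugates the reading by a word of length at most $s$. Changing the tree replaces the basis by words of length at most $3k$ in the old basis. This multiplies the reading on the right by an element of a fixed finite subset of $\Aut(A)$, hence by a bounded number of elementary automorphisms of size at most $1$. This proves the first assertion. The argument also applies if one edge is allowed to carry the empty label.

Consider the slide of $\gamma$ along $p$. Let $v$ be their initial vertex, and let $v_1$ and $v_2$ be the terminal vertices of $p$ and $\gamma$. These are distinct, as otherwise $\gamma\overline{p}$ would be an essential loop with trivial label. Let $G_0$ be the complement of the interior of $\gamma$ in $G$, and let $G''$ be obtained from $G_0$ by adding an edge with empty label from $v_1$ to $v_2$. Collapsing this edge gives $G'$, so every reading of $G'$ is a reading of $G''$.

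We compare readings of $G$ and $G''$ based at $v$, for spanning trees that extend the same maximal forest of $G_0$. Following $p$ and returning to $v$ in this forest gives a loop in $G_0$, which is a word $w$ of length at most $s$ in the basis loops of the component of $v$. If $G_0$ is connected, the two readings only differ in the basis element that crosses $\gamma$, which is multiplied by $w$. If $G_0$ has two components, the basis elements coming from the component of $v_2$ are conjugated by $w$, and the others are unchanged. In both cases, the two readings differ by at most $2k$ transvections of size at most $s$.
\end{proof}

A labelled graph is \emph{reduced} if it has no vertex of valence $1$, and admits no fold at a vertex of valence $2$. Any labelled graph $G$ can be made reduced by repeatedly deleting hanging edges and folding at vertices of valence $2$. Such a fold, followed by the deletion of the hanging edge it creates, collapses an embedded path with trivial label. Hence every reading of the resulting reduced graph is a reading of $G$.

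\subsection{Folding one scale at a time}\label{sec-scales}

The total volume is not a good measure of progress, because many slides may be needed in a very small subgraph. We will keep track of small subgraphs of all complexities. The \emph{complexity} of a graph $Y$ is
\begin{displaymath}
c(Y):=\sum_{Y'}(2b_1(Y')-1),
\end{displaymath}
where $Y'$ ranges over the components of $Y$ which are not trees. The \emph{core} of $Y$ is its largest subgraph without vertices of valence at most $1$; it has the same complexity as $Y$.

A map of graphs which is injective on first homology cannot decrease complexity. Indeed, if components of ranks $b^1,\dots,b^p\ge 1$ are sent to the same component, then this component has rank at least $\sum b^i$, and $2\sum b^i-1\ge\sum(2b^i-1)$. Moreover, if $Y$ is equal to its core, then deleting any edge of $Y$ strictly decreases its complexity.

For a labelled graph $G$ and $1\le c\le 2k-1$, let
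\begin{displaymath}
V_c(G):=\min\{\vol(Y)\mid Y\subseteq G,\ c(Y)\ge c\}.
\end{displaymath}
These numbers lie between $1$ and $s$. They do not increase under folds, and they are unchanged when a hanging edge is deleted.

\begin{lemma}\label{progress}
Let $G$ be a reduced labelled graph. There is a sequence of at most $18k^2$ slides from $G$ to a labelled graph $G'$, such that either $G'$ is isomorphic to $R$, or $V_c(G')\le(1-2^{-3k})V_c(G)$ for some $c$.
\end{lemma}

\begin{proof}[Proof of Proposition \ref{factorization}]
Starting from the subdivided rose with reading $\varphi$, we alternately reduce the graph and apply Lemma \ref{progress}, until we reach $R$. The quantity $\sum_c\log V_c$ is nonnegative, and is initially at most $(2k-1)\log s$. It never increases, and it drops by at least $2^{-3k}$ in each round except possibly the last. So there are at most $1+2^{3k}(2k-1)\log s$ rounds. The identity is a reading of $R$, and we conclude with Lemma \ref{cost}.
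\end{proof}

\begin{proof}[Proof of Lemma \ref{progress}]
The vertices of valence at least $3$ cut $G$ into $m\le 3k-3$ segments, which we call \emph{arcs}. Their labels are reduced words. Number them $\alpha_1,\dots,\alpha_m$ by nondecreasing length. Let $U_j:=\alpha_1\cup\dots\cup\alpha_j$, and let $Y_j$ be the core of $U_j$, so that $Y_0$ is empty and $Y_m=G$. We say that $j$ is a \emph{gap} if $j\in\{0,m\}$, or if $\vol(\alpha_{j+1})>\vol(U_j)$. We start with two observations.

First, if $j$ is a gap and $Y_j$ is nonempty, then
\begin{equation}\label{minimal}
V_{c(Y_j)}(G)=\vol(Y_j).
\end{equation}
Indeed, a subgraph $Y$ that realizes the minimum can be taken equal to its core, and is then a union of arcs. Its volume is at most $\vol(U_j)$, so it is contained in $U_j$, hence in $Y_j$. As $c(Y)\ge c(Y_j)$, we have $Y=Y_j$.

Second, let $i<j$ be consecutive gaps, and let $\ell:=\vol(\alpha_{i+1})$. Then $\vol(U_{i+1})\le 2\ell$, and $\vol(U_{h+1})\le 2\vol(U_h)$ for $i<h<j$. Therefore
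\begin{equation}\label{comparable}
\vol(Y_j)\le 2^m\ell.
\end{equation}

We now go through the gaps in increasing order. Let $i<j$ be consecutive gaps. Assume that so far, all folds have taken place in the image of $Y_i$, and that this image immerses in $R$. We will perform at most $2m$ slides in the image of $Y_j$. After this, either the image of $Y_j$ immerses in $R$ and we move on to the next gap, or one more fold gives the required decrease and we stop. If we never stop, the final graph immerses in $R$, so it is isomorphic to $R$. In all cases we use at most $2m^2+1\le 18k^2$ slides.

Call \emph{long} those of the arcs $\alpha_{i+1},\dots,\alpha_j$ that are contained in $Y_j$. If there are none, then $Y_j=Y_i$ and there is nothing to do. Otherwise, choose a \emph{middle edge} in each long arc, whose complement consists of two possibly trivial \emph{halves} of length at least $(\ell-2)/2$. Let $S$ be the complement in $Y_j$ of the interiors of the long arcs. The core of $S$ is $Y_i$. So $S$ can be built from $Y_i$ and finitely many isolated vertices by attaching arcs one at a time, each arc having its initial vertex in the part already built and its terminal vertex outside it. After $S$ is complete, we attach the nontrivial halves in the same way, oriented towards their middle edges. This gives an ordered list of at most $2m$ pieces.

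We treat the pieces in this order. Suppose that the image $Y$ of the part already built immerses in $R$, and let $\gamma$ be the next piece. It is still a segment with reduced label, and it only meets $Y$ in its initial vertex. Take the longest initial subpath of $\gamma$ whose label can be read along a path of $Y$ starting at that vertex, and if it is nontrivial, slide it along that path. No two vertices of $Y$ are identified, and what is left of $\gamma$, if anything, hangs from $Y$. By maximality, the new union immerses in $R$. At the end of this process, the image $\widehat{Y}$ of the complement of the middle edges in $Y_j$ immerses in $R$. Let $t$ be the total number of folds in these slides.

We claim that if $t<(\ell-2)/2$, then the image of $Y_j$ immerses in $R$. In this case all halves are longer than $t$. Let $\gamma$ be a half, with terminal vertex $v$, and let $t_1$ be the number of its edges that are folded when it is treated. Then $v$ is the end of a hanging segment, and its distance to the image of $S$, in the part built so far, is at least $\vol(\gamma)-t_1>t-t_1$. Later steps only add hanging segments, so they do not change this distance. The later slides follow paths that start in the image of $S$ and have length at most $t-t_1$, so none of them reaches $v$. It follows that the terminal vertices of the halves are distinct vertices of valence $1$ in $\widehat{Y}$. Since the labels of the arcs are reduced, adding the middle edges preserves immersion. This proves the claim.

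If the image of $Y_j$ does not immerse in $R$, we thus have $t\ge(\ell-2)/2$. We perform one more fold in this image, and call $G'$ the resulting graph. The image of $Y_j$ in $G'$ has complexity at least $c(Y_j)$, and volume at most $\vol(Y_j)-\ell/2$. By \eqref{comparable} and \eqref{minimal}, we get
\begin{displaymath}
V_{c(Y_j)}(G')\le(1-2^{-m-1})\vol(Y_j)\le(1-2^{-3k})V_{c(Y_j)}(G).\qedhere
\end{displaymath}
\end{proof}

\section{Products of hyperbolic spaces and random walks}

Actions on products are understood to be by isometries that preserve the product structure, possibly permuting the factors.

\begin{proof}[Proof of Corollary \ref{intro-products}]
After passing to a further finite index subgroup, we can assume that every factor is preserved. Let $\Phi$ be a positive power of a Nielsen automorphism that belongs to this subgroup. By Theorem \ref{invisible} and Lemma \ref{no-loxodromic}, the element $\Phi^n$ moves the basepoint by $O(\log n)$ in each factor, and by a bounded amount in each factor which is a quasi-tree. This proves the second assertion. The first follows because infinite cyclic subgroups of $\Out(F_N)$ are undistorted \cite{Ali02}.
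\end{proof}

Given a probability measure $\mu$ on $\Out(F_N)$, let $g_n:=s_1\cdots s_n$ be the product of $n$ independent increments with law $\mu$. If $\mu$ has finite first moment for an isometric action on a space $X$, its \emph{drift} in $X$ is the almost sure limit of $d_X(o,g_no)/n$, which exists by Kingman's theorem. The same definition applies to the asymmetric metric on $CV_N$. We keep the notation $H$ from Section \ref{sec-comparison}.

\begin{cor}\label{random-walks}
Let $\Gamma$ be a finite index subgroup of $\Out(F_N)$ acting on a hyperbolic space $X$, and let $\mu$ be a probability measure on $\Gamma\cap H$.
\begin{enumerate}
\item Assume that $X$ is a quasi-tree, or that $\Gamma=\Out(F_N)$. If $\mu$ has finite first moment in $CV_N$, then it has finite first moment in $X$, and its drift in $X$ is at most $K$ times its drift in $CV_N$, where $K$ does not depend on $\mu$.
\item Assume that the support of $\mu$ generates a group all of whose elements grow polynomially. Then all sample paths $(g_no)$ that converge to $\partial X$ have the same limit. If $\mu$ has finite support, then $d_X(o,g_no)=O(\log n)$.
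\end{enumerate}
\end{cor}

\begin{proof}
The first assertion follows from the linear bound in Theorem \ref{intro-domination}. In the second, the group generated by the support contains no loxodromic element by Theorem \ref{intro-classification}, so Lemma \ref{no-loxodromic} applies.
\end{proof}

\begin{rk}
The second assertion applies to every measure whose support generates a finite index subgroup of the free group $I_A(A)$. This group is nonamenable, so the Poisson boundary of such a measure is nontrivial \cite{KV83}. Yet every hitting measure obtained from a hyperbolic action of a finite index subgroup of $\Out(F_N)$ is a Dirac mass. On the other hand, by Theorems \ref{intro-classification} and \ref{BF} and Lemma \ref{no-loxodromic}, a subgroup of $H$ has at least two limit points in some hyperbolic action of a finite index subgroup of $\Out(F_N)$ (after intersecting it with that subgroup) if and only if it contains an exponentially growing element.
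\end{rk}

\end{document}
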